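\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\oG}{\overline{G}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
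\newcommand{\bl}{\mathsf b}

\begin{document}

\title{An automatic group with no rational growth series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit an automatic group whose growth series is irrational for every finite generating set. Thus Cannon's rationality theorem does not extend to automatic groups, however the generators are chosen. The group is a central extension by $\Z$ of a CAT(0) group. The proof has two independent parts. We give a geometric condition that is necessary for rational growth in central extensions of free products with infinite abelianization and undistorted center, and we use convex geometry in the plane to show that no word metric on our group satisfies it.
\end{abstract}

\maketitle

\section{Introduction}

Cannon \cite{Cannon} proved that cocompact discrete groups of isometries of hyperbolic space have rational growth, by showing that a finite amount of data governs how a geodesic can be continued. The theory of automatic groups \cite{ECHLPT} grew out of this observation. Rationality has since been deduced from hyperbolicity \cite{Gromov}, from the existence of a geodesic automatic structure \cite{EIZ}, from the falsification by fellow traveler property (fftp) of Neumann and Shapiro \cite{NS}, and from Antol\'in's relative fftp \cite{Antolin}, which covers the three previous cases.

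All of these hypotheses concern geodesics, whereas an automatic structure need not consist of geodesics. This leaves a basic question: \emph{does every automatic group have rational growth with respect to some finite generating set?}

The choice of generators matters. Stoll \cite{Stoll} found nilpotent groups having both rational and transcendental growth series. For the same phenomenon in a central extension of a surface group, see Shapiro \cite{Shapiro} and the account in \cite{PS}. It is much harder to exclude all generating sets at once. The two obstructions recorded by Duchin and Shapiro \cite[Section 1.1]{DS} are unsolvable word problem and intermediate growth, and neither can occur in an automatic group.

We answer the question in the negative. Generating sets are finite and symmetric, $|g|$ denotes word length with respect to a generating set $X$, and the \emph{growth series} of $(G,X)$ is
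$$B_X(t)=\sum_{n\geq 0}\sharp\{g\in G\mid |g|\leq n\}\,t^n.$$

\begin{thmx}\label{thm:A}
Let $G$ be the group with generators $a,b,c,a',b',c',r_a,r_b,r_c,z$, subject to the relations saying that $z$ is central and that
\begin{gather*}
[a,b]=[a',b']=1,\qquad abc=a'b'c'=1,\\
r_a^{-1}ar_a=a',\qquad r_b^{-1}br_b=b',\qquad r_c^{-1}cr_c=c'z.
\end{gather*}
Then
\begin{enumerate}
\item $G$ is automatic;
\item for every generating set $X$ of $G$, the series $B_X(t)$ is not rational. In fact, if $\rho$ is its radius of convergence, then it has no meromorphic continuation to a neighborhood of $\rho$.
\end{enumerate}
\end{thmx}

In particular, by \cite[Theorem 3.5]{Antolin}, no Cayley graph of $G$ has fftp relative to a regular spanning family of paths. On the other hand, $G$ is quasi-isometric to a CAT(0) group that does have a rational growth series (Proposition \ref{prop:qi}).

The obstruction measures how far one can move along the center by making a path slightly longer.

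\begin{defn}\label{def:gain}
Let $z$ be a central element of infinite order in a group $G$ with generating set $X$. For $g\in G$ and an integer $J\geq 0$, put
$$\nm g=\min_{k\in\Z}|gz^k|,\qquad T_J(g)=\max\{k\in\Z\mid |gz^k|\leq \nm g+J\}.$$
We say that $X$ has \emph{bounded gain} if, for some $J$, the function $T_{J+2}-T_J$ is bounded on $G$. Otherwise $X$ has \emph{unbounded gain}.
\end{defn}

\begin{thmx}\label{thm:B}
Let $G$ be a finitely generated group and let $\gen z$ be an undistorted, infinite cyclic, central subgroup. Suppose that $G/\gen z$ is a non-trivial free product and has infinite abelianization. If $X$ has unbounded gain, then $B_X(t)$ has no meromorphic continuation to a neighborhood of its radius of convergence.
\end{thmx}

\begin{thmx}\label{thm:C}
Every generating set of the group in Theorem \ref{thm:A} has unbounded gain.
\end{thmx}

The idea of Theorem \ref{thm:B} is as follows. The number of points of the ball of radius $n$ lying in a typical coset of $\gen z$ is the sum of a term linear in $n$, which is computed by an automaton, and a correction. Unbounded gain makes the correction tend to infinity while remaining $o(n)$, and a rational series cannot behave in this way.

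The difficulty is that an arbitrary Cayley graph may have several families of parallel geodesics that never merge. We call them lanes. Different lanes could drift along the center at different speeds, and then contribute corrections of both signs. (A related difficulty, caused by the several maximal components of a geodesic automaton, appears in the work of Calegari and Fujiwara \cite{CF}.) In Proposition \ref{prop:trans} we use a homomorphism to $\R$ to show that the lanes are permuted transitively, so that they all have the same statistics.

For Theorem \ref{thm:C}, we tilt the word length by a multiple of the central coordinate, as Neumann and Reeves \cite{NR} did for extensions of hyperbolic groups, and we study optimal paths through long chains of flats. Elder \cite{Elder} used such chains to rule out geodesic automatic structures for particular generating sets of some tubular groups. A CAT(0) group with a quasi-isometrically trivial central extension of unbounded Euler class, which has some of the flavor of our example, was constructed by Ascari and Milizia \cite{AM}.

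Sections \ref{sec:aut} and \ref{sec:gain} deal with the group of Theorem \ref{thm:A}. Sections \ref{sec:lanes} and \ref{sec:count} prove Theorem \ref{thm:B} and can be read independently of them.

\section{Notation and standard facts}\label{sec:not}

Paths in Cayley graphs are edge paths. Constants, including those implicit in $O(1)$, may depend on the group, the generating set and the auxiliary objects fixed along the way. We write $f\asymp g$ if $f/g$ lies between two positive constants.

By \cite[Theorem 2.3.5]{ECHLPT}, a regular language that maps bijectively onto a group is an automatic structure provided that the words representing adjacent elements label paths from $1$ that synchronously fellow travel, with a uniform constant. A letter is allowed to represent the identity.

For a convex function $F\colon\R^d\to\R$, we write $\partial F(x)$ for its set of subgradients at $x$. If $F$ is positively homogeneous, then $\partial F(x)$ is the compact convex set of linear functionals $\xi\leq F$ with $\xi(x)=F(x)$. The subdifferential of a sum of finite convex functions, each composed with an affine map, is given by the usual sum and chain rules \cite[Theorems 23.8 and 23.9]{Rock}.

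The \emph{min-plus product} of square real matrices is
$$(D\otimes D')(y,y'')=\min_{y'}\big(D(y,y')+D'(y',y'')\big).$$

\subsection{Splittings}\label{ssec:split}
Let $G$ be the fundamental group of a finite graph of groups \cite{Serre}, with any generating set, and let $o$ be a vertex of the Bass--Serre tree. Edges of the tree are cosets of edge groups. The orbit map is Lipschitz, and a path from $1$ to $g$ passes, in order, within bounded distance of the cosets given by the edges between $o$ and $go$.

For a free product $K=P*Q$ with word length $\nm\cdot$, these cosets are points, and we have the following familiar facts.
\begin{enumerate}
\item[(F1)] Only finitely many edges of the Cayley graph join the set of elements whose normal form begins in a given factor to its complement.
\item[(F2)] If the normal form of $k$ is the concatenation of those of $k_1$ and $k_2$, then $\nm k=\nm{k_1}+\nm{k_2}+O(1)$.
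\item[(F3)] If $k$ has normal form $s_1\cdots s_n$, then each vertex of a geodesic from $1$ to $k$ is within $O(1)$ of an element $s_1\cdots s_{i-1}s$ with $s$ in the same factor as $s_i$.
\end{enumerate}
The last one holds because a geodesic that enters a side branch of the tree has to leave it through the same bounded set.

\section{The automatic structure}\label{sec:aut}

In this section and the next, $G$ is the group of Theorem \ref{thm:A}.

Let $\Lambda\cong\Z^2$ be the additive group generated by $a,b,c$ with $a+b+c=0$. We place it in the Euclidean plane so that $u\cdot u=1$ and $u\cdot v=-1/2$ for distinct $u,v\in\{a,b,c\}$. The group $G$ is the fundamental group of a graph of groups with two vertex groups
$$A=\gen{a,b,z}\cong\Lambda\times\Z,\qquad A'=\gen{a',b',z}\cong\Lambda\times\Z,$$
joined by four edges, indexed by $u\in\{0,a,b,c\}$. The edge $u$ has group $\gen{u,z}$, and the edge $0$ is the maximal tree. Put $r_0=1$, $\chi(c)=1$ and $\chi(0)=\chi(a)=\chi(b)=0$, so that $ur_u=r_uu'z^{\chi(u)}$ for all four edges.

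In $K=G/\gen z$ the edge $0$ has trivial group and does not separate. Hence $K=P*\Z$ with $P$ non-trivial.

An \emph{expression} is a product
\begin{equation}\label{eq:expr}
x_0\,r_{u_1}\,x_1\,r_{u_2}^{-1}\,x_2\,r_{u_3}\cdots r_{u_k}^{\pm1}\,x_k\,z^n,
\end{equation}
where $x_i\in\Lambda$ is read in $A$ for even $i$ and in $A'$ for odd $i$. It is \emph{reduced} if there is no $1\leq i<k$ with $u_i=u_{i+1}$ and $x_i\in\Z u_i$. Let $y\in\Z^k$, with $y_i=0$ whenever $u_i=0$. \emph{Sliding by $y$} replaces $x_i$ and $n$ by
\begin{equation}\label{eq:slide}
x_i(y)=x_i-y_iu_i+y_{i+1}u_{i+1},\qquad n(y)=n+\sum_{i=1}^k(-1)^i\chi(u_i)y_i,
\end{equation}
where $u_0=u_{k+1}=0$. It does not change the element represented. By the normal form theorem for graphs of groups, each element of $G$ has a reduced expression with $k$ of any prescribed parity, and this expression is unique up to sliding.

We would like to slide until each $x_i$ is orthogonal to $u_i$. This requires fractional slides, and we round them to the nearest integer. The rounding behaves like Booth's signed binary expansion \cite{Booth}: a small change of the element alters only boundedly many digits.

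Given an expression and $1\leq i\leq k$, put
$$\varepsilon_i=u_i\cdot u_{i+1}\in\{1,0,-\tfrac12\},\qquad
\kappa_i=\begin{cases}\lceil x_i\cdot u_i\rceil&\text{if }\varepsilon_i=1,\\ x_i\cdot u_i&\text{otherwise.}\end{cases}$$
Note that $\kappa_i\in\frac12\Z$. Define $\sigma_{k+1}=0$ and $\sigma_i=\kappa_i+\varepsilon_i\sigma_{i+1}$.

\begin{defn}
A reduced expression is \emph{normal} if $\sigma_i\in(-\frac12,\frac12]$ for all $i$.
\end{defn}

Sliding by $y$ replaces $\sigma_i$ by $\sigma_i-y_i$, and $\sigma_i=0$ when $u_i=0$. So every reduced expression slides to a unique normal one.

Suppose that $\sigma_{i+1}\in(-\frac12,\frac12]$. Then $\sigma_i$ lies in the same interval exactly in the following cases:
\begin{enumerate}
\item[(N1)] $\varepsilon_i=1$ and $\kappa_i=0$;
\item[(N2)] $\varepsilon_i=0$ and $\kappa_i\in\{0,\frac12\}$;
\item[(N3)] $\varepsilon_i=-\frac12$, and either $\kappa_i=0$, or $\kappa_i=\frac12$ and $\sigma_{i+1}\geq0$, or $\kappa_i=-\frac12$ and $\sigma_{i+1}<0$.
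\end{enumerate}
In these cases $\sigma_i$ has the sign of $\kappa_i$ if $\kappa_i\neq0$, and otherwise it has the sign of $\varepsilon_i\sigma_{i+1}$.

For $u\in\{a,b,c\}$, let $p_u$ generate $\Lambda\cap u^\perp$ and choose $q_u\in\Lambda$ with $q_u\cdot u=\frac12$. In a normal expression, if $u_i=u\neq0$ then $x_i=mp_u+\delta q_u$ with $m\in\Z$ and $\delta\in\{0,\pm1\}$, and we spell $x_i$ as $p_u^mq_u^\delta$. If $u_i=0$, we spell $x_i$ as $a^mb^{m'}$. We use separate letters for the two copies of $\Lambda$, and we keep $r_0^{\pm1}$ as letters. Let $\cL$ be the set of spellings of normal expressions with $k$ even, and let $n(g)$ be the exponent of $z$ in the word of $\cL$ that represents $g$.

\begin{prop}\label{prop:aut}
The language $\cL$ is an automatic structure for $G$, and $n\colon G\to\Z$ is Lipschitz. In particular, $\gen z$ is undistorted.
\end{prop}

\begin{proof}
The language maps bijectively onto $G$. An automaton reading from right to left can check (N1)--(N3) by remembering $u_{i+1}$, the sign of $\sigma_{i+1}$ and the exponent $\delta$. Given these conditions, being reduced just means that $x_i\neq0$ whenever $1\leq i<k$ and $u_i=u_{i+1}$. Since reversal preserves regularity, $\cL$ is regular.

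Consider the following moves on reduced expressions of either parity: changing $n$ by $1$; adding $a$, $b$ or $c$ to $x_k$; and appending an edge letter followed by $x_{k+1}=0$, provided that the result is reduced. Up to sliding, right multiplication by a generator is a composition of boundedly many such moves and their inverses. So it is enough to compare a normal expression with the one obtained by making a move and then sliding, by $y$ say, to restore normality. The first move is harmless.

The other two moves change $\kappa_k$ by some $\delta$ with $|\delta|\leq1$, leave the earlier $\kappa_i$ unchanged, and leave $\sigma_{k+1}=0$. For $\tau\in[0,1]$ and $i\leq k$, put
$$\sigma_i(\tau)=\sigma_i+\tau\delta\,\varepsilon_i\cdots\varepsilon_{k-1}.$$
Then $y_i$ is the integer with $\sigma_i(1)-y_i\in(-\frac12,\frac12]$, so $|y_i|\leq1$. Call a maximal interval of indices on which $u_i$ is constant and non-zero a \emph{run}. By (N1), both $\sigma_i(\tau)$ and $y_i$ are constant on runs.

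We claim that $y$ is non-zero on at most three runs. Suppose that $y_i\neq0$. Then $\delta\,\varepsilon_i\cdots\varepsilon_{k-1}\neq0$, and $\sigma_i(\tau)\in\frac12+\Z$ for some $\tau$. Whenever $\varepsilon_j=-\frac12$ and $j<k$, we have $\sigma_{j+1}(\tau)=2\kappa_j-2\sigma_j(\tau)$. It follows that $\sigma_j(\tau)\in\Z$ on all later runs. Thus different runs require different values of $\tau$. Moreover, for every run except the last one, $\tau$ satisfies $\sigma_k(\tau)\in\Z$, and this condition has at most two solutions. The claim follows.

By \eqref{eq:slide}, only boundedly many $x_i$ change, each by a bounded amount, and every partial sum of $\sum(-1)^i\chi(u_i)y_i$ has absolute value at most $3$. So $n$ changes by a bounded amount. Also, the prefixes of the two expressions that end with the $i$th edge letter differ by a bounded element of the abelian vertex group containing $x_i$, and the lengths of their spellings differ by a bounded amount. The two spellings of $x_i$ have the same shape and boundedly different exponents, as do the final powers of $z$. Therefore the two paths synchronously fellow travel.

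Finally, $n(z^k)=k$, so $\gen z$ is undistorted.
\end{proof}

\section{Chains of flats and proof of Theorem \ref{thm:C}}\label{sec:gain}

We will derive a contradiction from the following.

\begin{hyp}\label{hyp:gain}
The group $G$ of Theorem \ref{thm:A} has a generating set $X$ with bounded gain, say $T_{J+2}-T_J\leq C$ with $C>0$. We put $\theta=1/C$ and
$$L(g)=\inf_{k\in\Z}\big(|gz^k|-\theta k\big).$$
\end{hyp}

\subsection{Paths that are optimal for two lengths}

\begin{lem}\label{lem:tilt}
Assume Hypothesis \ref{hyp:gain}. Then $L$ is finite, and every coset of $\gen z$ contains an element $g^+$ with $|g^+|\leq\nm{g^+}+J$ and $|g^+|\leq L(g^+)+J$.
\end{lem}

\begin{proof}
Let $g\in G$ and $x\in X$. Then $|gxz^{T_J(g)}|\leq\nm g+J+1$. If $\nm{gx}=\nm g+1$, this gives $T_J(gx)\geq T_J(g)$. In any case it gives $T_{J+2}(gx)\geq T_J(g)$, and hence $T_J(gx)\geq T_J(g)-C$. Along a geodesic from $1$ to $g$, at most $|g|-\nm g$ steps fail to increase $\nm\cdot$. As $T_J(1)\geq0$, we get $T_J(g)\geq-C(|g|-\nm g)$.

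Apply this to $gz^k$, noting that $T_J(gz^k)=T_J(g)-k$. We obtain $L(g)\geq\nm g-\theta T_J(g)$. The element $g^+=gz^{T_J(g)}$ has $T_J(g^+)=0$, so $L(g^+)\geq\nm{g^+}\geq|g^+|-J$.
\end{proof}

The function $L$ is subadditive, $L(g)\leq|g|$, and $L(gz)=L(g)+\theta$. For $x\in\Lambda$, read in $A$, put
$$N(x)=\lim_{n\to\infty}\nm{x^n}/n,\qquad F(x)=\lim_{n\to\infty}L(x^n)/n,$$
and define $N'$ and $F'$ by reading $x$ in $A'$. As for any subadditive function on $\Z^2$, these limits extend to convex, positively homogeneous functions on $\R^2$, and on $\Lambda$ we have
$$N(x)\leq\nm x\leq N(x)+o(|x|),\qquad F(x)\leq L(x)\leq F(x)+o(|x|).$$
The same holds for $N'$ and $F'$. There is a homomorphism $G\to\Lambda$ that kills $z$ and the $r_u$ and is the identity on both copies of $\Lambda$, so $N$ and $N'$ are norms. The conjugacy relations give
\begin{equation}\label{eq:match}
N(u)=N'(u),\qquad F(\pm u)=F'(\pm u)\pm\theta\chi(u)\qquad(u\in\{a,b,c\}).
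\end{equation}
Write $N_i,F_i$ for $N,F$ if $i$ is even, and for $N',F'$ if $i$ is odd. We use formula \eqref{eq:slide} also for real $x_i$ and $y$.

\begin{lem}\label{lem:chain}
Assume Hypothesis \ref{hyp:gain}. Let $k$ be even, let $u_1,\dots,u_k\in\{a,b,c\}$, and let $x_0,\dots,x_k\in\R^2$ with $x_i\notin\R u_{i+1}$ for $i<k$. Suppose that $0$ is the unique minimizer of $\Phi(y)=\sum_iN_i(x_i(y))$ on $\R^k$. Then there are $\xi_i\in\partial F_i(x_i)$ such that
$$(\xi_i-\xi_{i-1})(u_i)=(-1)^i\,\theta\chi(u_i)\qquad(1\leq i\leq k).$$
\end{lem}

\begin{proof}
The conclusion says that $0\in\partial\Psi(0)$, where
$$\Psi(y)=\sum_iF_i(x_i(y))+\theta\sum_i(-1)^i\chi(u_i)y_i.$$
So we have to show that $0$ minimizes $\Psi$. In this proof, constants may depend on the $u_i$ and $x_i$.

For large $M$, choose $x_i^M\in\Lambda$ within bounded distance of $Mx_i$. The expression \eqref{eq:expr} with these entries is reduced. Choose its exponent $n$ so that the element $g$ it represents satisfies the inequalities of Lemma \ref{lem:tilt}. A geodesic from $1$ to $g$ passes, in order, near the $k$ cosets of edge groups determined by the expression. Hence there are $y^M\in\Z^k$ and integers $n_i$ with sum $n(y^M)$ such that
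\begin{equation}\label{eq:cut}
\sum_i|x_i^M(y^M)z^{n_i}|\leq|g|+O(1).
\end{equation}
Since $|g|\leq\nm g+J\leq M\Phi(0)+o(M)$, this gives $\Phi(y^M/M)\leq\Phi(0)+o(1)$. As $\Phi$ is convex with a unique minimizer, $y^M/M\to0$.

Next, \eqref{eq:cut} and the inequality $|g|\leq L(g)+J$ show that, for every $y'\in\Z^k$,
\begin{align*}
\sum_iF_i(x_i^M(y^M))+\theta n(y^M)&\leq L(g)+O(1)\\
&\leq\sum_iL(x_i^M(y'))+\theta n(y')+O(1).
\end{align*}
Given $y\in\R^k$, take $y'=My+O(1)$, cancel $\theta n$, divide by $M$ and let $M\to\infty$. The result is $\Psi(0)\leq\Psi(y)$.
\end{proof}

\subsection{A common tangent}
We know nothing about the norms $N$ and $N'$ beyond \eqref{eq:match}, but this is enough to find chains to which Lemma \ref{lem:chain} applies. List $a,-c,b,-a,c,-b$ as $d_0,\dots,d_5$, with indices modulo $6$, and orient the plane so that this order is counterclockwise. Note that $d_{i+2}=d_{i+1}-d_i$.

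\begin{lem}\label{lem:tangent}
Let $N$ and $N'$ be norms on $\R^2$ that agree on $a$, $b$ and $c$. There are a linear functional $\zeta\leq\min(N,N')$ and an index $i$ with the following property. The cones $\cC=\{\zeta=N\}$ and $\cC'=\{\zeta=N'\}$ are non-zero, and their counterclockwise boundary rays both lie in the sector from $d_i$ (included) to $d_{i+1}$ (excluded).
\end{lem}

\begin{proof}
For any $\zeta\leq\min(N,N')$, the cones $\cC$ and $\cC'$ are closed and convex, contain no line, and contain the same vectors $d_j$. If some $\partial N(d_j)$ meets $\partial N'(d_j)$, take $\zeta$ in the intersection and choose $i$ with $d_i\in\cC$ and $d_{i+1}\notin\cC$.

Otherwise, for each $j$, the sets $\partial N(d_j)$ and $\partial N'(d_j)$ are disjoint segments of one affine line. Call $j$ \emph{positive} if the functionals in the first take larger values on $d_{j+1}$ than those in the second, and \emph{negative} otherwise. The indices $j$ and $j+3$ have the same sign, so the signs cannot alternate. Exchanging $N$ and $N'$ if necessary, we find $i$ such that $i$ and $i+1$ are positive.

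Put $f_1(s)=N(d_i+sd_{i+2})$ and $f_2(s)=N'(d_i+sd_{i+2})$. These convex functions agree at $0$ and at $1$, and at each of these points all subderivatives of $f_1$ exceed those of $f_2$. Let $m_0=\max\partial f_1(0)$ and $m_1=\min\partial f_2(1)$, so that $m_0\leq f_1(1)-f_1(0)\leq m_1$. For $m\in[m_0,m_1]$, both minima in
$$\min_{s\in\R}\big(f_1(s)-ms\big)-\min_{s\in\R}\big(f_2(s)-ms\big)$$
are attained in $[0,1]$. This continuous function of $m$ is positive at $m_0$ and negative at $m_1$, so it vanishes at some $m\in(m_0,m_1)$. The graphs of $f_1$ and $f_2$ then have a common supporting line of slope $m$, which touches them only over $(0,1)$.

Let $\zeta$ be the linear functional such that this line is the graph of $s\mapsto\zeta(d_i+sd_{i+2})$. On an open half-plane, $N-\zeta$ and $N'-\zeta$ are non-negative and attain the value $0$. By convexity they are non-negative everywhere. The cones $\cC$ and $\cC'$ meet the open sector between $d_i$ and $d_{i+1}$ and contain neither of these vectors, as required.
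\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{proof}
Assume Hypothesis \ref{hyp:gain}. Take $\zeta$ as in Lemma \ref{lem:tangent}, and let $w$ and $w'$ span the counterclockwise boundary rays of $\cC$ and $\cC'$. Let $\cW$ be the set of $u\in\{a,b,c\}$ that are parallel to neither $w$ nor $w'$. It has at least two elements, and $\det(w,u)$ and $\det(w',u)$ have the same sign for $u\in\cW$. Replacing $\zeta$ by $-\zeta$ changes the signs of $w$ and $w'$. So if $\cW$ omits a vector $v\in\{a,b,c\}$, we may assume that
\begin{equation}\label{eq:sign}
w=v\quad\text{or}\quad w'=-v.
\end{equation}

Let $u_1,\dots,u_k$ be any sequence in $\cW$ with $k$ even. Put $x_i=w$ for even $i$ and $x_i=w'$ for odd $i$. We claim that Lemma \ref{lem:chain} applies. We have
$$\Phi(y)\geq\sum_i\zeta(x_i(y))=\sum_i\zeta(x_i)=\Phi(0),$$
and equality forces each $x_i(y)$ to lie in $\cC$ or $\cC'$, according to the parity of $i$. Choose positive multiples $\eta_i$ of $\det(x_i,\cdot)$ such that $\eta_{i-1}(u_i)=\eta_i(u_i)$. Then $\sum\eta_i(x_i(y))=\sum\eta_i(x_i)=0$. In the case of equality every term $\eta_i(x_i(y))$ is non-positive, so all of them vanish and $x_i(y)\in\R x_i$. Since $u_{i+1}\notin\R x_i$, we get successively $y_1=0,\dots,y_k=0$. This proves the claim.

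Consider the affine lines of functionals
$$\ell=\{\xi\mid\xi(w)=F(w)\},\qquad\ell'=\{\xi\mid\xi(w')=F'(w')\}.$$
For $u\in\cW$, the equation $(\xi-\psi_u\xi)(u)=\theta\chi(u)$ defines an affine bijection $\psi_u\colon\ell\to\ell'$. Let $\Sigma$ be the group of affine maps of $\ell$ generated by the maps $\psi_{u}^{-1}\psi_{\tilde u}$ with $u,\tilde u\in\cW$. Fix $u_*\in\cW$ and put
$$I=\partial F(w)\cap\psi_{u_*}^{-1}\big(\partial F'(w')\big).$$
Any $h\in\Sigma$ can be written as $\psi_{u_k}^{-1}\cdots\psi_{u_2}^{-1}\psi_{u_1}$ with $u_1=u_*$. Apply Lemma \ref{lem:chain} to $n$ repetitions of the sequence $u_1,\dots,u_k$. It gives a point $\xi_0$ with $\xi_0,h\xi_0,\dots,h^{n-1}\xi_0\in I$. By compactness, some forward orbit of $h$ lies entirely in $I$. The closed convex hull of this orbit is mapped into itself, so $h$ fixes a point of $I$.

In particular, $\Sigma$ contains no non-trivial translation, and hence it is abelian. A non-trivial affine map of a line has at most one fixed point, so all of $\Sigma$ fixes some $\xi\in I$. Then $\xi'=\psi_u\xi$ does not depend on $u\in\cW$. We have found $\xi\in\partial F(w)$ and $\xi'\in\partial F'(w')$ with
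$$(\xi-\xi')(u)=\theta\chi(u)\qquad\text{for all }u\in\cW.$$

If $\cW=\{a,b,c\}$, adding the three equations gives $0=\theta$, a contradiction. If $\cW$ omits $v$, adding the two equations gives $(\xi-\xi')(v)=\theta\chi(v)-\theta$. We now use \eqref{eq:sign}. If $w=v$, then $(\xi-\xi')(v)\geq F(v)-F'(v)$. If $w'=-v$, then $(\xi-\xi')(v)\geq F'(-v)-F(-v)$. By \eqref{eq:match}, both right-hand sides equal $\theta\chi(v)$, which is again a contradiction.
\end{proof}

\section{Lanes in free products}\label{sec:lanes}

The following is in force in this section and the next.

\begin{hyp}\label{hyp:free}
The group $G$ has generating set $X$ and an undistorted, infinite cyclic, central subgroup $\gen z$. The quotient $K=G/\gen z=P*Q$ has infinite abelianization, and $P$ and $Q$ are non-trivial. We put $\oG=G/\gen{z^m}$, where $m\geq1$ will be chosen in Lemma \ref{lem:m}, and we write $\dist$ for the word metric of $\oG$.
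\end{hyp}

By the normal form of $g\in\oG$, and by $\nm g$, we mean the normal form and the length of its image in $K$. Thus $\dist(1,g)=\nm g+O(1)$.

\subsection{Distance matrices}
A \emph{block} is an element $pq\in K$ with $p\in P\setminus\{1\}$ and $q\in Q\setminus\{1\}$. There are infinitely many blocks, and they freely generate a monoid. From now on, a \emph{word} means a word in the blocks. We lift each block $\bl$ to an element of $G$ of length $\nm\bl+O(1)$, so that words also denote elements of $G$ and of $\oG$.

Let $H\subseteq\oG$ be the set of elements whose normal form is empty or begins in $P$. By (F1), we can fix a finite set $Y\subseteq H$ which is invariant under $z$, contains $1$ and all vertices of $H$ adjacent to its complement, and is closed under deleting initial blocks. If a path starts in $Y$, then its first vertex in $wH$ belongs to $wY$, for any word $w$. Hence the $Y\times Y$ matrices
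$$D_w(y,y')=\dist(y,wy')$$
satisfy $D_{ww'}=D_w\otimes D_{w'}$. The same holds if $w$ and $w'$ are words multiplied by powers of $z$.

Let $[w]$ be the class of $D_w$ modulo the addition of a constant to all entries. The entries are integers of size $\nm w+O(1)$, so the classes of non-empty words form a finite semigroup $\cM$. We make one adjustment to the lifts: we choose distinct blocks $\bl_1,\bl_2$ with the same class and multiply the lift of $\bl_2$ by $z$. After this, $[\bl_2]=[\bl_1z]$.

Fix a word $e$ such that $[e]$ is an idempotent in the minimal ideal of $\cM$. As in any finite semigroup, $\Gamma=[e]\cM[e]$ is then a group with identity $[e]$. Replacing $e$ by a power, we assume that it has more syllables than any element of $Y$. A word is \emph{framed} if it has the form $eve$. The group $\Gamma$ is the set of classes of framed words. From $[e\bl_2e]=[e\bl_1e][ez]$ we get $[ez]\in\Gamma$, and therefore
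\begin{equation}\label{eq:z}
[uz^i]\in\Gamma\quad\text{for every framed word $u$ and every $i$.}
\end{equation}

Subtracting a constant from $D_e$ gives a matrix $E$ with $E\otimes E=E$. It satisfies the triangle inequality, so $E(y,y)\geq0$. For framed $u$ we have $E\otimes D_u=D_u=D_u\otimes E$. Call $y$ \emph{critical} if $E(y,y)=0$. The condition $E(y,y')+E(y',y)=0$ forces $y$ and $y'$ to be critical, and it is an equivalence relation on critical points. Let $\Omega$ be a set of representatives, and let $Y_\alpha$ be the class of $\alpha\in\Omega$. For $y\in Y_\alpha$, the triangle inequality gives
\begin{equation}\label{eq:class}
E(y,\cdot)=E(y,\alpha)+E(\alpha,\cdot),\qquad E(\cdot,y)=E(\cdot,\alpha)+E(\alpha,y).
\end{equation}
A sequence of indices realizing an entry of a high power of $E$ contains a repetition, and the repeated index must be critical. Hence
\begin{equation}\label{eq:factor}
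E(y,y')=\min_{\alpha\in\Omega}\big(E(y,\alpha)+E(\alpha,y')\big).
\end{equation}

The next lemma is a form of the known description of groups of min-plus matrices; see \cite{IJK}. We include the short proof.

\begin{lem}\label{lem:perm}
There is a right action $\alpha\mapsto\alpha^u$ of $\Gamma$ on $\Omega$ such that, for framed $u$ and with $\ell(\alpha,u)=D_u(\alpha,\alpha^u)$,
\begin{equation}\label{eq:perm}
D_u(\alpha,\cdot)=\ell(\alpha,u)+E(\alpha^u,\cdot),\qquad D_u(\cdot,\alpha^u)=E(\cdot,\alpha)+\ell(\alpha,u).
\end{equation}
Moreover, $\ell(\alpha,uu')=\ell(\alpha,u)+\ell(\alpha^u,u')$ and $\ell(\alpha,u)\geq1$.
\end{lem}

\begin{proof}
Choose a matrix $D'$ in the class $[u]^{-1}$ with $D_u\otimes D'=E$. Then $D'\otimes D_u$ differs from $E$ by a constant, which is zero because $D_u\otimes D'\otimes D_u=D_u$. Let $\alpha\in\Omega$. By \eqref{eq:factor} and the equality $E=D_u\otimes E\otimes D'$, there is $\beta\in\Omega$ with $D_u(\alpha,\beta)+D'(\beta,\alpha)=0$. For all $y\in Y$,
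\begin{align*}
D_u(\alpha,y)&\leq D_u(\alpha,\beta)+E(\beta,y)\leq D_u(\alpha,\beta)+D'(\beta,\alpha)+D_u(\alpha,y),\\
D_u(y,\beta)&\leq E(y,\alpha)+D_u(\alpha,\beta)\leq D_u(y,\beta)+D'(\beta,\alpha)+D_u(\alpha,\beta).
\end{align*}
In each line the outer terms are equal, which gives \eqref{eq:perm} with $\alpha^u=\beta$.

Two rows of $E$ indexed by distinct points of $\Omega$ do not differ by a constant, and neither do two such columns. So $\beta$ is determined by $\alpha$ and $[u]$, and $\alpha\mapsto\beta$ is injective. By \eqref{eq:perm}, $D_{uu'}(\alpha,\cdot)=\ell(\alpha,u)+D_{u'}(\alpha^u,\cdot)$. This shows that we have an action and that $\ell$ is additive. Finally, $\alpha\neq u\alpha^u$ by the assumption on the length of $e$.
\end{proof}

Thus, for framed words $u_1,u_2,\dots$ and $\alpha\in\Omega$, the vertices $\alpha$, $u_1\alpha^{u_1}$, $u_1u_2\alpha^{u_1u_2},\dots$ lie on a geodesic. These sequences are the \emph{lanes} of the introduction.

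\subsection{The lanes are permuted transitively}

\begin{prop}\label{prop:trans}
The action of $\Gamma$ on $\Omega$ is transitive.
\end{prop}

\begin{proof}
Let $\varphi\colon\oG\to\mathbb Q$ be a homomorphism with $\max_{x\in X}\varphi(x)=1$, and put
$$\exc(g,h)=\dist(g,h)-\varphi(g^{-1}h)\geq0.$$
This function is left invariant and Lipschitz, satisfies the triangle inequality, is additive along geodesics, and takes values in a discrete set. Let $H^-$ be the set of elements whose normal form is empty or ends in $Q$. For $\alpha,\beta\in\Omega$, define
$$f(\alpha)=\liminf_{h\in H,\ h\to\infty}\exc(\alpha,eh),\qquad f^-(\beta)=\liminf_{h\in H^-,\ h\to\infty}\exc(1,he\beta).$$
These numbers are finite. Indeed, if $x\in X$ and $\varphi(x)=1$, then $\exc(1,x^n)=0$. Adding at most one fixed syllable on the left of $x^n$ gives an element of $H$, and adding at most one on the right gives an element of $H^-$. By discreteness, each of these lower limits is a lower bound for all sufficiently long $h$, and it is attained by arbitrarily long $h$.

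Let $v\in H\cap H^-$. Then $v$ is a word times a power of $z$. We claim that, if $v$ is long enough,
\begin{equation}\label{eq:exc}
\exc(\alpha,eve\beta)\geq f(\alpha)+f^-(\beta)\qquad\text{for all }\alpha,\beta\in\Omega.
\end{equation}
A geodesic from $\alpha$ to $eve\beta$ has a subpath from $eY$ to $evY$ whose interior lies in $eH\setminus evH$. It therefore contains a vertex $eh$, far from both $e$ and $ev$, with $h\in H$ and $h^{-1}v\in H^-$. Splitting the geodesic at $eh$ proves \eqref{eq:exc}.

Next we show that, for any given pair $(\alpha,\beta)$, equality holds in \eqref{eq:exc} for some arbitrarily long $v$. Choose long elements $h_1\in H$ and $h_2\in H^-$ attaining $f(\alpha)$ and $f^-(\beta)$, and put $v=h_1h_2$. By the triangle inequality, $\exc(\alpha,eve\beta)\leq f(\alpha)+f^-(\beta)$. Since $\exc(1,h_i)=O(1)$, we have
$$\nm v\geq\varphi(v)\geq\nm{h_1}+\nm{h_2}-O(1).$$
If $v$ were not in $H$, a geodesic from $h_1$ to $v$ would meet $Y$, so that $\nm{h_2}\geq\nm{h_1}+\nm v-O(1)$. This is impossible when $h_1$ is long. Thus $v\in H$. The same argument applied to $v^{-1}=h_2^{-1}h_1^{-1}$, with $P$ and $Q$ exchanged, gives $v\in H^-$.

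Now consider the functions $\pi\colon\Omega\to\R$ satisfying
\begin{equation}\label{eq:pot}
\pi(\beta)\leq\pi(\alpha)+E(\alpha,\beta)\qquad\text{for all }\alpha,\beta\in\Omega.
\end{equation}
The average of the rows $E(\alpha,\cdot)$, $\alpha\in\Omega$, satisfies these inequalities strictly whenever $\alpha\neq\beta$. Perturbing it, we obtain a solution $\pi$ for which $\pi-\varphi+f$ has a unique minimizer $\alpha_0$ in $\Omega$.

Let $\beta\in\Omega$. Choose $v$ so that \eqref{eq:exc} holds, with equality at $(\alpha_0,\beta)$, and put $u=eve$. By \eqref{eq:z}, $[u]\in\Gamma$. Let $\alpha$ be the point with $\alpha^u=\beta$. By \eqref{eq:perm} and \eqref{eq:pot},
$$\pi(\alpha)+D_u(\alpha,\beta)\leq\pi(\alpha_0)+E(\alpha_0,\alpha)+D_u(\alpha,\beta)=\pi(\alpha_0)+D_u(\alpha_0,\beta).$$
Subtract $\varphi(u\beta)+f^-(\beta)$ from both sides and use \eqref{eq:exc}. We get
$$(\pi-\varphi+f)(\alpha)\leq(\pi-\varphi+f)(\alpha_0).$$
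So $\alpha=\alpha_0$, and $\beta$ is in the orbit of $\alpha_0$.
\end{proof}

\subsection{Heights}
Lift the elements of $Y$ to $G$. The label of a path in $\oG$ from $y$ to $wy'$ represents an element $y^{-1}wy'z^{mk}$ of $G$, and we call $k$ the \emph{height} of the path. Heights add under concatenation. A path of length $n$ has height $O(n+1)$, because $|w|=O(\nm w)$ and $\gen z$ is undistorted. Let $\cH(y,w,y')\subseteq\Z$ be the set of heights of geodesics from $y$ to $wy'$.

\begin{lem}\label{lem:reroute}
Let $u,u'$ be framed words, $\alpha\in\Omega$ and $y\in Y_\alpha$.
\begin{enumerate}
\item[(i)] If $y''\in Y_{\alpha^{uu'}}$, then
$$\cH(y,uu',y'')=\bigcup_{y'\in Y_{\alpha^u}}\big(\cH(y,u,y')+\cH(y',u',y'')\big).$$
\item[(ii)] If $y'\in Y_{\alpha^u}$, then the Hausdorff distance between $\cH(y,u,y')$ and $\cH(\alpha,u,\alpha^u)$ is $O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
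By \eqref{eq:class} and \eqref{eq:perm}, for every $y'\in Y$,
$$D_u(y,y')+D_{u'}(y',y'')-D_{uu'}(y,y'')=E(\alpha^u,y')+E(y',\alpha^u).$$
This vanishes exactly when $y'\in Y_{\alpha^u}$, which proves (i).

For (ii), let $y_1\in Y_\alpha$. A geodesic from $y$ to $uy'$ passes through a vertex $ey_2$ with $y_2\in Y$. Replace the part before this vertex by a geodesic from $y_1$ to $ey_2$. The length increases by at most $E(y_1,y)$. By \eqref{eq:class}, this number equals $D_u(y_1,y')-D_u(y,y')$, so the new path is geodesic. The old and the new initial segments have bounded length, so the height changes by $O(1)$. The other endpoint is treated in the same way, using the final $e$ of $u$.
\end{proof}

Write $\cH(\alpha,u)=\cH(\alpha,u,\alpha^u)$. Let $M^+(\alpha,u)$ and $M^-(\alpha,u)$ be its maximum and minimum, and let $W=M^+-M^-$ be its \emph{width}. Lemma \ref{lem:reroute} implies
\begin{equation}\label{eq:add}
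M^\pm(\alpha,uu')=M^\pm(\alpha,u)+M^\pm(\alpha^u,u')+O(1).
\end{equation}
The purpose of the parameter $m$ is to remove congruence conditions on heights.

\begin{lem}\label{lem:m}
The integer $m$ and the word $e$ can be chosen so that either all the sets $\cH(\alpha,u)$ are singletons, or one of them contains two consecutive integers.
\end{lem}

\begin{proof}
First carry out the construction with $m=1$, using a word $e_1$. Suppose that some set $\cH(\alpha_1,u_1)$ contains two integers differing by $m>0$. Replacing $u_1$ by a power, we may assume that it fixes $\alpha_1$.

Now repeat the construction with this $m$, replacing $Y$ by its preimage. We can take $e$ to be a power of $e_1we_1$, where $[w]$ lies in the new minimal ideal, and we choose the power so that $e$ fixes $\alpha_1$ in the first construction. Put $u_2=eu_1e$. In $K$ there are two geodesics from $\alpha_1$ to $u_2\alpha_1$ whose labels differ in $G$ by $z^m$. By Lemma \ref{lem:perm}, all concatenations of these labels are geodesic in $K$.

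Let $u=u_2^{m|\Gamma|}$, where $\Gamma$ is the new group, and let $y\in Y$ be a lift of $\alpha_1$. Concatenating $m|\Gamma|$ of the labels, we obtain two geodesics in $\oG$ from $y$ to $uy$ with consecutive heights. We also see that $D_{uu}(y,y)=2D_u(y,y)$. Since $[u]=[e]$, this means that $E(y,y)=0$, so $y\in Y_\alpha$ for some $\alpha$. By Lemma \ref{lem:reroute}(i), $\cH(\alpha,eeuee)$ contains two consecutive integers.
\end{proof}

We fix such $m$ and $e$ from now on.

\section{Counting along lanes and proof of Theorem \ref{thm:B}}\label{sec:count}

For $h\in\oG$ and $j\geq0$, let $\nu_j(h)$ be the number of preimages of $h$ in $G$ of length at most $\dist(1,h)+j$. Then
\begin{equation}\label{eq:B}
B_X(t)=\sum_{j\geq0}t^j\sum_{h\in\oG}\nu_j(h)\,t^{\dist(1,h)},\qquad\nu_j(h)=O(\nm h+j+1).
\end{equation}

\subsection{Random words}\label{ssec:random}
Call a word \emph{free} if it does not contain $ee$. Let $V$ be the set of words $v$ such that $ee$ occurs in $vee$ only as a suffix. Put $\cU=\{eve\mid v\in V\}$, and let $\cU^+$ be the semigroup generated by $\cU$. Cutting at successive first occurrences of $ee$ shows that $\cU$ generates $\cU^+$ freely.

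Fix a block $\bl_0$ that does not occur in $e$. The same cutting shows that $ew\bl_0e\in\cU^+$ for every word $w$. In particular, $ue\bl_0e\in\cU^+$ for every framed $u$. So every element of $\Gamma$ is the class of a word in $\cU^+$.

The normal form of $h\in\oG$ can be written uniquely as $qwp$, where $q\in Q$, $p\in P$ and $w$ is a word. Call $h$ \emph{regular} if $w$ contains two disjoint occurrences of $ee$. The regular elements are precisely the products
$$h=g_1Ug_2,\qquad g_1\in\cG_1,\quad U\in\cU^+,\quad g_2\in\cG_2,$$
and this decomposition is unique. Here $\cG_1$ consists of one lift to $\oG$ of each $qve$ with $q\in Q$ and $v\in V$, and $\cG_2$ consists of all lifts of the elements $evp$ with $v$ free and $p\in P$. By (F2),
\begin{equation}\label{eq:length}
\dist(1,h)=\nm{g_1}+\nm U+\nm{g_2}+O(1).
\end{equation}

The next lemma and the subsequent choice of $\rho$ follow the divergence argument of Dal'bo, Otal and Peign\'e \cite{DOP}.

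\begin{lem}\label{lem:gap}
There is $\rho_0\in(0,1]$ such that the series $\sum t^{\nm g}$, taken over any of $\cU$, $\cG_1$, $\cG_2$ or the set of non-regular elements, converges for $|t|<\rho_0$, and the series over $\cU$ diverges at $\rho_0$.
\end{lem}

\begin{proof}
Let $\rho_0$ be the radius of convergence of the series over free words. Blocks are free, so the series over $P$ and over $Q$ converge at every positive $t$ at which this one does. The elements of the four sets are concatenations of boundedly many free words, syllables and copies of $e$. Convergence now follows from (F2).

Let $\cA\subseteq K$ consist of the elements whose normal form does not contain $ee$ once its first and last syllables are deleted. It contains the free words, and each of its elements is a concatenation of a free word and at most four syllables. So the series over $\cA$ and over free words converge at the same positive $t$.

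By (F3), each vertex of a geodesic from $1$ to $k\in\cA$ is close to some $k'\in\cA$ with $k'^{-1}k\in\cA$. Thus the number $a_n$ of elements of $\cA$ of length at most $n$ satisfies $a_{n+n'}\leq a_{n+C}\,a_{n'+C}$ for some $C$. The sequence $a_{n+2C}$ is then submultiplicative, so $a_{n+2C}\geq\rho_0^{-n}$. If $\rho_0<1$, it follows that the series over $\cA$ diverges at $\rho_0$. If $\rho_0=1$, it diverges because $\cA$ is infinite. Finally, $ev\bl_0e\in\cU$ for every free word $v$.
\end{proof}

Consider the $\Omega\times\Omega$ matrix
$$\mathbf A(t)_{\alpha\beta}=\sum_{u\in\cU,\ \alpha^u=\beta}t^{\ell(\alpha,u)}.$$
By Proposition \ref{prop:trans}, it is irreducible for $0<t<\rho_0$. It vanishes at $t=0$, and its row sums tend to infinity as $t\to\rho_0$. So there is $\rho\in(0,\rho_0)$ such that $\mathbf A(\rho)$ has spectral radius $1$. Let $\mathbf v$ be a positive vector with $\mathbf A(\rho)\mathbf v=\mathbf v$.

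Define a Markov chain on $\Omega$ as follows: from $\alpha$, choose $u\in\cU$ with probability $\rho^{\ell(\alpha,u)}\mathbf v(\alpha^u)/\mathbf v(\alpha)$, and move to $\alpha^u$. Start it from its stationary distribution, let $u_1,u_2,\dots$ be the words chosen, and put $U_n=u_1\cdots u_n$. Conditioned on any initial state, the probability that $U_n$ equals a given $U\in\cU^n$ is $\asymp\rho^{\nm U}$. This has two consequences. First, the laws of $(u_i)$ for different initial states have the same null sets. Second, for $f\geq0$ and $\rho/2\leq t<\rho$,
\begin{equation}\label{eq:abel}
\sum_{U\in\cU^+}f(U)\,t^{\nm U}\asymp\sum_{n\geq1}\EE\big[f(U_n)\,(t/\rho)^{\nm{U_n}}\big].
\end{equation}

Note that $\nm{U_n}\geq n-O(1)$. Since $\rho<\rho_0$, the lengths $\nm{u_i}$ have uniformly exponential tails. Hence $\EE\nm{U_n}^2=O(n^2)$. Also, with $\Delta_n=\max_{i\leq n}\nm{u_i}$, the probability that $\Delta_n>\delta n$ decays exponentially for each $\delta>0$.

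\subsection{The main term}
Let $h=g_1Ug_2$ be regular. A geodesic from $1$ to $h$ passes through $g_1Y$ and then through $g_1UY$. By \eqref{eq:factor} and \eqref{eq:perm},
$$D_U(y,y')=\min_{\alpha\in\Omega}\big(E(y,\alpha)+\ell(\alpha,U)+E(\alpha^U,y')\big).$$
Since $g_1$ ends with $e$, we have $\dist(1,g_1\alpha)\leq\dist(1,g_1y)+E(y,\alpha)$. Since $g_2$ begins with $e$, we have $\dist(\alpha^U,g_2)\leq E(\alpha^U,y')+\dist(y',g_2)$. Therefore
$$\dist(1,h)=\min_{\alpha\in\Omega}\big(\dist(1,g_1\alpha)+\ell(\alpha,U)+\dist(\alpha^U,g_2)\big).$$
Let $\alpha(h)$ be the first minimizer in a fixed ordering of $\Omega$. It depends only on $g_1$, $g_2$ and $[U]$, and
\begin{equation}\label{eq:nu0}
\nu_0(h)\geq\sharp\cH(\alpha(h),U).
\end{equation}
Put $W(h)=W(\alpha(h),U)$ if $h$ is regular, and $W(h)=0$ otherwise.

\begin{lem}\label{lem:main}
The series $S(t)=\sum_{h\in\oG}W(h)\,t^{\dist(1,h)}$ extends meromorphically to the disc $|t|<\rho_0$.
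\end{lem}

\begin{proof}
Group the terms according to $\alpha(h)$ and $[U]$, and sum over $g_1$ and $g_2$ first. By Lemma \ref{lem:gap}, $S(t)$ is a linear combination, with coefficients holomorphic in the disc, of the series
$$S_{\alpha,\gamma}(t)=\sum_{U\in\cU^+,\ [U]=\gamma}W(\alpha,U)\,t^{\ell(\alpha,U)}\qquad(\alpha\in\Omega,\ \gamma\in\Gamma).$$
Fix $\alpha$. Let the \emph{type} of $U$ consist of $[U]$ and the two functions on $Y_{\alpha^U}$ given by
$$y\mapsto\max\cH(\alpha,U,y)-M^+(\alpha,U),\qquad y\mapsto\min\cH(\alpha,U,y)-M^-(\alpha,U).$$
Give the empty word a type of its own, with $W=\ell=0$. By Lemma \ref{lem:reroute}(ii), there are finitely many types. By Lemma \ref{lem:reroute}(i), the type of $U$ and the word $u\in\cU$ determine the type of $Uu$ and the increments of $\ell$ and $W$. These increments are $\nm u+O(1)$ and $O(\nm u)$, respectively.

Let $\mathbf A_1(t)$ be the transition matrix between types in which each $u$ is weighted by $t$ raised to the increment of $\ell$. Let $\mathbf A_2(t)$ be the matrix in which this weight is further multiplied by the increment of $W$. Both are holomorphic in the disc, and $\mathbf A_1(0)=0$. The series $S_{\alpha,\gamma}$ is a sum of entries of $(I-\mathbf A_1)^{-1}\mathbf A_2(I-\mathbf A_1)^{-1}$.
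\end{proof}

\subsection{Three estimates for the correction}
First we show that the heights along a lane almost fill an interval.

\begin{lem}\label{lem:holes}
For each $\alpha\in\Omega$, we have $\EE\big[W(\alpha,U_n)+1-\sharp\cH(\alpha,U_n)\big]=O(1)$.
\end{lem}

\begin{proof}
This is trivial in the first case of Lemma \ref{lem:m}, so assume that some $\cH(\alpha_*,u_*)$ contains two consecutive integers. Appending $e\bl_0e$, we may assume that $u_*\in\cU^+$. By transitivity, we can build a word $\sigma\in\cU^+$ that takes each lane in turn to $\alpha_*$ and then reads $u_*$. For each $\beta\in\Omega$, the set $\cH(\beta,\sigma)$ then contains a pair $k_\beta,k_\beta+1$.

Divide $u_1,\dots,u_n$ into consecutive strings with as many factors as $\sigma$, and call a string a \emph{site} if it equals $\sigma$. Given the past, each string is a site with probability bounded away from $0$. So there is $\delta>0$ such that the number $q$ of sites is at least $\delta n$, except with exponentially small probability.

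Write $U_n=w_1\cdots w_l$, where each $w_i$ is a site or one of the remaining factors, and put $\alpha_i=\alpha^{w_1\cdots w_i}$. A \emph{route} is a choice of points $y_i\in Y_{\alpha_i}$, with $y_0=\alpha$ and $y_l=\alpha_l$, and of integers $k_i\in\cH(y_{i-1},w_i,y_i)$. By Lemma \ref{lem:reroute}(i), $\cH(\alpha,U_n)$ is the set of heights $\sum k_i$ of routes. Say that a site $w_i$ is \emph{open} if $y_{i-1}=\alpha_{i-1}$, $y_i=\alpha_i$ and $k_i=k_{\alpha_{i-1}}$. If a route has height $k$ and $s$ open sites, then $k,k+1,\dots,k+s$ all belong to $\cH(\alpha,U_n)$.

By Lemma \ref{lem:reroute}(ii), there is an integer $C$ such that any site can be opened while changing the height by at most $C$. Only $y_{i-1},y_i,k_{i-1},k_i,k_{i+1}$ need to change, and the sites that were already open stay open. Start from a highest and from a lowest route, and open their sites one at a time. Then transform one of the two resulting routes into the other by copying its data from left to right, adjusting the next $k_i$ when necessary. During this second stage all $q$ sites stay open, and each step changes the height by $O(\Delta_n)$.

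We obtain a sequence of routes from a highest to a lowest one. Outside an event of exponentially small probability, $q$ exceeds both $C$ and all the height changes in the second stage. Discard the first $C$ and the last $C$ routes. Each remaining step changes the height by at most the number of open sites in either of the two routes involved. Hence $\cH(\alpha,U_n)$ contains every integer between $M^-(\alpha,U_n)+C^2$ and $M^+(\alpha,U_n)-C^2$.

On the exceptional event we use $W(\alpha,U_n)=O(\nm{U_n})$ and the Cauchy--Schwarz inequality.
\end{proof}

Next, a bounded amount of extra length has a sublinear effect.

\begin{lem}\label{lem:upper}
For each $j\geq0$ there is a function $f_j\geq0$ on $\cU^+$ such that $\EE f_j(U_n)=o(n)$ and, for all regular $h=g_1Ug_2$,
$$\nu_j(h)\leq W(h)+f_j(U)+O(\nm{g_1}+\nm{g_2}+j).$$
\end{lem}

\begin{proof}
Consider the paths from $y$ to $Uy'$ of length at most $D_U(y,y')+j$, for all $y,y'\in Y$. Let $\omega_j(U)$ be the diameter of the set of their heights. Cutting paths from $1$ to $h$ at $g_1Y$ and $g_1UY$ gives
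$$\nu_j(h)\leq\omega_j(U)+O(\nm{g_1}+\nm{g_2}+j).$$
So we take $f_j(U)=\max_\alpha\big(\omega_j(U)-W(\alpha,U)\big)$. The variables $f_j(U_n)/n$ are bounded in $L^2$, and it suffices to show that they tend to $0$ almost surely.

The Markov chain is irreducible, hence ergodic. By \eqref{eq:add} and Kingman's subadditive ergodic theorem \cite{Kingman}, there are constants $\mu^\pm$ such that, almost surely,
\begin{equation}\label{eq:lln}
M^\pm(\alpha,U_n)=\mu^\pm n+o(n),
\end{equation}
where $\alpha$ is the initial state. Since all initial states give the same null sets, \eqref{eq:lln} holds almost surely for all $\alpha$ at once. Fix a sequence $(u_i)$ for which this is true and $\Delta_n=o(n)$. Each $U_i$ permutes $\Omega$, so \eqref{eq:add} gives
\begin{equation}\label{eq:unif}
M^\pm(\beta,u_{i+1}\cdots u_{i'})=\mu^\pm(i'-i)+o(n),
\end{equation}
uniformly in $\beta\in\Omega$ and $0\leq i<i'\leq n$.

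Take one of the paths defining $\omega_j(U_n)$, and mark on it vertices $U_iy_i$ with $y_i\in Y$, $0\leq i\leq n$, in this order and including its endpoints. Let $s_i$ be the amount by which its length up to the $i$th mark exceeds $\dist(y_0,U_iy_i)$. The integers $s_i$ are non-decreasing and lie in $[0,j]$. If $s_i=s_{i'}$, then the path is geodesic between these two marks.

Label $i$ by $(s_i,y_i,[U_i])$, where we set $[U_0]=[e]$. Suppose that $i<i'<i''$ have the same label. The words $u_{i+1}\cdots u_{i'}$ and $u_{i'+1}\cdots u_{i''}$ both have class $[e]$, and the path is geodesic from mark $i$ to mark $i''$. So $2E(y_i,y_i)=E(y_i,y_i)$, that is, $y_i$ is critical. By Lemma \ref{lem:reroute}(ii) and \eqref{eq:unif}, the height of this part of the path lies between $\mu^-(i''-i)-o(n)$ and $\mu^+(i''-i)+o(n)$.

Now move from $0$ to $n$ by the following rule. If the current label occurs at least twice more, jump to its last occurrence, and otherwise advance by one. Each label is visited at most twice, so there are at most $2(j+1)|Y||\Gamma|$ moves. Each advance by one contributes $O(\Delta_n+j)$ to the height. Therefore $\omega_j(U_n)\leq(\mu^+-\mu^-)n+o(n)$. By \eqref{eq:lln}, $f_j(U_n)=o(n)$.
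\end{proof}

Finally, unbounded gain makes this effect unbounded.

\begin{lem}\label{lem:lower}
Suppose that $X$ has unbounded gain. There is $j_1$ with the following property. For every $N$ there is $\sigma_N\in\cU^+$ such that $\nu_{j_1}(h)\geq\nu_0(h)+N$ whenever $h=g_1Ug_2$ is regular and $U$ contains $\sigma_N$.
\end{lem}

\begin{proof}
Let $g\in G$. Adding at most one fixed syllable at each end turns its normal form into a word $w_g$. Suppose that $U$ contains $w_g$. Among the preimages of $h$ of length $\dist(1,h)$, let $\tilde h$ be the highest one, that is, the one with the largest power of $z$. A geodesic from $1$ to $\tilde h$ projects to a geodesic in $\oG$, which passes near both ends of the occurrence of $w_g$. So it has a subpath of length $\nm g+O(1)$ whose label represents $g'gz^kg''$, where $g'$ and $g''$ have bounded length. Hence there is $J$, independent of $g$ and $h$, such that $|gz^k|\leq\nm g+J$. In particular, $k\leq T_J(g)$.

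Choose $k'\equiv k\pmod m$ with $T_{J+2}(g)-m<k'\leq T_{J+2}(g)$, and replace the subpath by a geodesic for $g'gz^{k'}g''$. This shows that the preimage $\tilde hz^{k'-k}$ of $h$ has length at most $\dist(1,h)+j_1$, with $j_1$ independent of $g$ and $h$. The exponent $k'-k$ is greater than $T_{J+2}(g)-T_J(g)-m$, and it is bounded above in terms of $g$ alone.

Since $T_{J+2}-T_J$ is unbounded, we can choose $g^{(1)},\dots,g^{(N)}$ successively so that the corresponding ranges of exponents are positive and pairwise disjoint. Put $\sigma_N=e\,w_{g^{(1)}}\cdots w_{g^{(N)}}\bl_0e$. If $U$ contains $\sigma_N$, we obtain $N$ distinct preimages higher than $\tilde h$. They are counted by $\nu_{j_1}(h)$ and not by $\nu_0(h)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}
Let $t=\rho-\epsilon$ with $\epsilon>0$ small, and put
$$R_j(t)=\sum_{h\in\oG}\big(\nu_j(h)-W(h)\big)\,t^{\dist(1,h)}.$$
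We estimate these sums with \eqref{eq:length} and \eqref{eq:abel}. By Lemma \ref{lem:gap}, the sums over $g_1$, over $g_2$ and over non-regular elements remain bounded as $\epsilon\to0$, even when weighted by length. We obtain the following.
\begin{enumerate}
\item[(a)] $|R_j(t)|=O((j+1)\epsilon^{-2})$ uniformly in $j$, since $\EE\nm{U_n}=O(n)$.
\item[(b)] $R_j(t)\geq R_0(t)\geq-O(\epsilon^{-1})$, by \eqref{eq:nu0} and Lemma \ref{lem:holes}.
\item[(c)] $\epsilon^2R_j(t)\to0$ for each fixed $j$, by (b) and Lemma \ref{lem:upper}.
\item[(d)] $\epsilon\big(R_{j_1}(t)-R_0(t)\big)\to+\infty$.
\end{enumerate}
To see (d), choose $C$ such that $\PP(\nm{U_n}\leq Cn)\geq3/4$ for all $n$. For any $N$, the probability that $U_n$ contains $\sigma_N$ tends to $1$. Keep only the terms with one fixed pair $(g_1,g_2)$. Then Lemma \ref{lem:lower} and \eqref{eq:abel} give
$$R_{j_1}(t)-R_0(t)\geq\delta N\sum_{n\geq n_0(N)}(t/\rho)^{Cn},$$
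where $\delta>0$ does not depend on $N$. The last sum is asymptotic to $\rho/(C\epsilon)$, and $N$ is arbitrary.

By \eqref{eq:B}, and since $\rho<1$, the series $B_X$ and $S$ converge for $|t|<\rho$, and
$$R(t):=B_X(t)-\frac{S(t)}{1-t}=\sum_{j\geq0}t^jR_j(t).$$
From (b) and (d) we get $\epsilon R(t)\to+\infty$. From (a), (c) and dominated convergence we get $\epsilon^2R(t)\to0$. If $R$ were meromorphic at $\rho$, it would have a pole of order strictly between $1$ and $2$, which is absurd. By Lemma \ref{lem:main}, $S(t)/(1-t)$ is meromorphic at $\rho$. Hence $B_X$ is not, and $\rho$ is its radius of convergence.
\end{proof}

\section{Proof of Theorem \ref{thm:A} and a comparison}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:aut}, $G$ is automatic and $\gen z$ is undistorted. The quotient $K=P*\Z$ is a non-trivial free product with infinite abelianization. Every generating set has unbounded gain by Theorem \ref{thm:C}, so Theorem \ref{thm:B} gives (2).
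\end{proof}

The irrationality is caused by the single letter $z$ in the last relation. Deleting it gives the group $K\times\Z$, which has the same large-scale geometry.

\begin{prop}\label{prop:qi}
The group $G$ of Theorem \ref{thm:A} is bi-Lipschitz equivalent to $K\times\Z$. The latter is a CAT(0) group and has rational growth for some generating set.
\end{prop}

\begin{proof}
The function $n$ of Proposition \ref{prop:aut} is Lipschitz and satisfies $n(gz)=n(g)+1$. So $g\mapsto(g\gen z,n(g))$ is a bi-Lipschitz bijection.

The group $K$ is the fundamental group of a complex with one vertex, made of two tori and three cylinders. Divide each of these five pieces into two equilateral triangles. The link of the vertex consists of two hexagons, in each of which the opposite vertices are joined by additional paths of length $3$. It has girth $6$, so the universal cover is CAT(0).

The $1$-skeleton of the universal cover is a Cayley graph of $K$. It is a bridged graph, and hence weakly modular \cite{Chepoi}. Thus two vertices at distance $k\geq1$ from $1$ have a common neighbor at distance $k-1$, provided that they are adjacent or have a common neighbor at distance $k+1$. Apply this repeatedly, starting at the end of a minimal non-geodesic path. It produces a shorter path with the same endpoints that stays within distance $2$ of the given one. So this Cayley graph has fftp, and its growth is rational by \cite{NS}. The same is then true of its product with a line.
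\end{proof}

\begin{rem}
We do not know whether $G$ is biautomatic. Our estimates also do not exclude a singularity such as $(\rho-t)^{-3/2}$, so they do not show that the growth series of $G$ is always transcendental.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Antolin} Y. Antol\'in, \emph{Counting subgraphs in fftp graphs with symmetry}, arXiv:1802.05213.

\bibitem{AM} D. Ascari and F. Milizia, \emph{Weakly bounded cohomology classes and a counterexample to a conjecture of Gromov}, arXiv:2207.03972.

\bibitem{Booth} A. D. Booth, \emph{A signed binary multiplication technique}, Quart. J. Mech. Appl. Math. 4 (1951), 236--240.

\bibitem{CF} D. Calegari and K. Fujiwara, \emph{Combable functions, quasimorphisms, and the central limit theorem}, Ergodic Theory Dynam. Systems 30 (2010), 1343--1369.

\bibitem{Cannon} J. W. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984), 123--148.

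\bibitem{Chepoi} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000), 109--124.

\bibitem{DS} M. Duchin and M. Shapiro, \emph{Rational growth in the Heisenberg group}, arXiv:1411.4201.

\bibitem{Elder} M. J. Elder, \emph{Patterns theory and geodesic automatic structure for a class of groups}, arXiv:math/0611876.

\bibitem{ECHLPT} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{EIZ} D. B. A. Epstein, A. R. Iano-Fletcher and U. Zwick, \emph{Growth functions and automatic groups}, Experiment. Math. 5 (1996), 297--315.

\bibitem{Gromov} M. Gromov, \emph{Hyperbolic groups}, Essays in group theory, MSRI Publ. 8, Springer, 1987, 75--263.

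\bibitem{IJK} Z. Izhakian, M. Johnson and M. Kambites, \emph{Tropical matrix groups}, arXiv:1203.2449.

\bibitem{Kingman} J. F. C. Kingman, \emph{The ergodic theory of subadditive stochastic processes}, J. Roy. Statist. Soc. Ser. B 30 (1968), 499--510.

\bibitem{NR} W. D. Neumann and L. Reeves, \emph{Central extensions of word hyperbolic groups}, Ann. of Math. 145 (1997), 183--192.

\bibitem{NS} W. D. Neumann and M. Shapiro, \emph{Automatic structures, rational growth, and geometrically finite hyperbolic groups}, Invent. Math. 120 (1995), 259--287.

\bibitem{PS} I. Pak and D. Soukup, \emph{Algebraic and arithmetic properties of the cogrowth sequence of nilpotent groups}, arXiv:2210.09419.

\bibitem{Rock} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Shapiro} M. Shapiro, \emph{Growth of a $PSL_2\mathbb R$ manifold group}, Math. Nachr. 167 (1994), 279--312.

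\bibitem{Stoll} M. Stoll, \emph{Rational and transcendental growth series for the higher Heisenberg groups}, Invent. Math. 126 (1996), 85--109.

\end{thebibliography}

\end{document}
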